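\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sine}{\mathsf{Sine}_\beta}
\newcommand{\HP}{\mathcal{HP}_{\beta,\delta}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\eqdef}{\overset{\mathrm{def}}{=}}

\title{\large\bf AN EXACT SOLUTION OF $\mathsf{Sine}_\beta$ FOR EVERY $\beta$: JANOSSY DENSITIES, CORRELATIONS AND STOCHASTIC ZETA MOMENTS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the full law of the $\Sine$ process in an arbitrary bounded interval, for every $\beta>0$. Its Janossy densities and correlation functions of all orders are given by a convergent series of Fredholm type. The terms are integrals of explicit deterministic functions, made of Gamma functions, sines and one hypergeometric series of Jack polynomials. The method also solves the Hua-Pickrell processes with complex parameter and the hard edge processes. It evaluates the joint moments of the stochastic zeta function, through which Assiotis and Najnudel expressed the supercritical Fyodorov-Keating constant. The main tool is a deformation of inclusion-exclusion that removes the absolute values from the log-gas interaction.
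\end{abstract}

\tableofcontents

\section{Introduction}

For $\beta=1,2,4$ every local statistic of Dyson's log-gas \cite{Dyson} can be written down, as a Fredholm determinant or Pfaffian with an explicit kernel. This paper supplies a replacement for these formulae at an arbitrary inverse temperature. Theorem \ref{Thm1} gives the whole local law in the bulk, Theorem \ref{Thm2} gives the joint moments of the limiting characteristic polynomial, and Theorem \ref{Thm3} treats the hard edge. All three come from one identity for finite sets of points on a line.

We first recall the objects involved and what is known about them.

\subsection{The local law of $\Sine$}

Let $\beta>0$ and $\Re\delta>-1/2$. The circular Jacobi ensemble $\mathcal{CJ}_{N,\beta,\delta}$ is the probability measure on $(-\pi,\pi)^N$ with density proportional to
\begin{equation*}
\prod_{j<k}\left|\ee^{\ii\varphi_j}-\ee^{\ii\varphi_k}\right|^\beta\prod_{j=1}^N\left(1-\ee^{-\ii\varphi_j}\right)^{\delta}\left(1-\ee^{\ii\varphi_j}\right)^{\overline\delta}.
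\end{equation*}
The points $N\varphi_j$ converge in law to the Hua-Pickrell process $\HP$, see \cite{ANorbital,LiValko}. For $\delta=0$ the ensemble is C$\beta$E and the limit is $\Sine$, with intensity $1/2\pi$, constructed in \cite{KillipStoiciu,ValkoVirag}.

For an interval $J$, let $J^n_<$ be the set of its $n$-element subsets. We identify these with increasing $n$-tuples and write $\dd X$ for Lebesgue measure. The Janossy densities $\mathbf j_J$ of a simple point process $\boldsymbol\Xi$ are defined by requiring, for bounded measurable $G$,
\begin{equation*}
\mathbb E\left[G(\boldsymbol\Xi\cap J)\right]=\sum_{n\ge0}\int_{J_<^n}G(X)\,\mathbf j_J(X)\,\dd X.
\end{equation*}
To know them is to know the process. We write $\boldsymbol\rho^{(n)}(X)$ for the $n$-th correlation function.

$\bullet$ \textbf{Special values of $\beta$.} Beyond $\beta=1,2,4$, Forrester \cite{Forrester92,ForresterBook} expressed all correlation functions at even $\beta$ by a hypergeometric function of $n\beta$ variables, in which each of the $n$ points is repeated $\beta$ times. For rational $\beta$ there are integral formulae of Ha \cite{Ha} for two points and of Okounkov \cite{Okounkov} for $n$ points. Their dimension grows with the numerator and the denominator of $\beta$. None of these expressions has a meaning at irrational $\beta$.

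$\bullet$ \textbf{General $\beta$.} Qu and Valk\'o \cite{QuValko} described the pair correlation through a diffusion and through an infinite system of differential equations. Assiotis and Najnudel \cite{AN} wrote every $\boldsymbol\rho^{(n)}$ as a joint moment of a random entire function, and considered a fully explicit evaluation of that moment unlikely for generic $\beta$. Li, Qu, Valk\'o and Vir\'ag \cite{LQVV} found further stochastic representations, and proved that the pair correlation is analytic in $\beta$. Large distances are studied in \cite{DumazMalvy,AssiotisBKT}. Fang \cite{Fang1,Fang2,Fang3} computed the first corrections when points merge. We know of no deterministic formula in the literature for $\boldsymbol\rho^{(n)}$, $n\ge3$, at any irrational $\beta$.

\subsection{Moments of stochastic zeta}

Li and Valk\'o \cite{LiValko} proved that the ensembles $\mathcal{CJ}_{N,\beta,\delta}$ can be coupled so that, almost surely and locally uniformly in $z\in\mathbb C$,
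\begin{equation}\label{LV}
\ee^{-\ii z/2}\prod_{j=1}^N\frac{\ee^{\ii z/N}-\ee^{\ii\varphi_j}}{1-\ee^{\ii\varphi_j}}\longrightarrow\boldsymbol\xi^{\beta,\delta}(z).
\end{equation}
The limit is the Hua-Pickrell stochastic zeta function, and its zeros form $\HP$. The moments $\mathbb E\prod_j|\boldsymbol\xi^{\beta,\delta}(u_j)|^{a_j}$ describe Fisher-Hartwig singularities that merge at the microscopic scale. For $\beta=2$, two such singularities lead to Painlev\'e V \cite{ClaeysKrasovsky}, and Fahs \cite{Fahs} treated any number of them up to a bounded factor. For separated singularities at general $\beta$ see \cite{CMNN}.

These moments also govern the supercritical moments of moments. Let $\mathsf X_N$ be the C$\beta$E characteristic polynomial, $k\in\mathbb N$, $s>0$ and $2ks^2>\beta$. Settling a conjecture of Fyodorov and Keating \cite{FyodorovKeating}, Assiotis and Najnudel \cite{AN} showed that the $k$-th moment of $\frac1{2\pi}\int_{-\pi}^{\pi}|\mathsf X_N(\ee^{\ii\varphi})|^{2s}\dd\varphi$ is asymptotic to $\mathfrak c^{(\beta)}(k;s)N^{2k^2s^2/\beta-k+1}$, where
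\begin{equation}\label{FK}
\mathfrak c^{(\beta)}(k;s)=\mathcal F^{(\beta)}_{k;s}\,\mathbb E\left[\left(\int_{\mathbb R}\left|\boldsymbol\xi^{\beta,ks}(x)\right|^{2s}\dd x\right)^{k-1}\right]
\end{equation}
and $\mathcal F^{(\beta)}_{k;s}$ is explicit.

\subsection{Main results}

Throughout, $\theta=\beta/2$. We also fix $\eta\in\mathbb R$. It will stand for $\Im\delta$, so a reader interested only in $\Sine$ can put $\eta=0$.

Let $\D_u$ be the Dirac mass at $u$, and $\D_Y=\sum_{y\in Y}\D_y$. A \emph{charge} is a finite sum $\nu=\sum_l a_l\D_{u_l}$ with distinct real positions $u_l$ and complex weights $a_l$. We always write
\begin{equation*}
A=\sum_la_l,\qquad \kappa_\pm=\frac A2\pm\ii\eta,\qquad \nu_Y=\nu+\beta\D_Y .
\end{equation*}
Passing from $\nu$ to $\nu_Y$ adds $|Y|\beta$ to $A$ and $|Y|\theta$ to $\kappa_\pm$. The charge is \emph{non-resonant} if $A+k\theta\notin\mathbb Z$ for all integers $k\ge0$. For a finite set $Y\subset\mathbb R$ avoiding the $u_l$, put
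\begin{equation*}
\mathsf W(\nu,Y)=\prod_{\substack{y,y'\in Y\\y<y'}}(y'-y)^\beta\prod_{y\in Y}\prod_l|y-u_l|^{a_l},\qquad \chi(Y)=\prod_{y\in Y}\ee^{-\pi\eta\sgn y}.
\end{equation*}
We use two kinds of shifted factorial, the second indexed by a partition $\lambda$:
\begin{equation*}
[x]_m=\prod_{k=0}^{m-1}\sin\pi(x+k\theta),\qquad \{x\}_\lambda=\prod_{p\ge1}\prod_{q=1}^{\lambda_p}\big(x+\theta(p-1)-(q-1)\big).
\end{equation*}
Let $C_\lambda$ be the Jack symmetric function with parameter $1/\theta$ in the convention of \cite{Macdonald}, normalised by $\sum_{|\lambda|=d}C_\lambda=p_1^d$. For a symmetric function $f$, we denote by $f[p_n=c_n]$ its value when the power sums $p_1,p_2,\dots$ are replaced by $c_1,c_2,\dots$.

\begin{defn}\label{DefIngredients}
For a non-resonant charge $\nu$ with $\Re A>-1$ and a set $Y$ of $m$ points, define
\begin{align}
\mathfrak g(A)&\eqdef\frac{\theta^A\,\Gamma(1+\theta)\Gamma(1+\kappa_+)\Gamma(1+\kappa_-)}{2\pi\,\Gamma(1+A)\Gamma(1+A+\theta)},\qquad \mathfrak g_m(A)\eqdef\prod_{k=0}^{m-1}\mathfrak g(A+k\beta),\label{gdef}\\
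\Psi(\nu)&\eqdef\ee^{\frac\ii2\sum_la_lu_l}\sum_\lambda\frac{\{\kappa_+\}_\lambda}{\{A\}_\lambda}\,\frac{\theta^{|\lambda|}}{|\lambda|!}\,C_\lambda\Big[p_n=-\frac1\theta\sum_la_l(\ii u_l)^n\Big],\label{Psidef}\\
\mathsf v(\nu,Y)&\eqdef(-1)^m\sum_{\sigma\in\{\pm1\}^Y}\frac{[\kappa_++k\theta]_j\,[\kappa_-+j\theta]_k}{[A+(m-1)\theta]_m}\,\phi(\nu,Y,\sigma).\label{vdef}
\end{align}
In \eqref{vdef}, $j$ and $k$ are the numbers of plus and minus signs in $\sigma$, and, with $\sgn0=0$,
\begin{equation*}
\phi(\nu,Y,\sigma)\eqdef\exp\bigg(\frac{\ii\pi}2\sum_{y\in Y}\sigma_y\Big(\sum_la_l\sgn(y-u_l)+\theta\sum_{y'\in Y}\sgn(y-y')\Big)\bigg).
\end{equation*}
\end{defn}

Formula \eqref{gdef} will be used for resonant $A$ as well. The function $\Psi$ is entire in the positions, by Lemma \ref{LemSeries}. The function $\mathsf v$ depends on the positions only through their order.

From now on $J$ is a compact interval containing $0$ and the $u_l$. For a function $F$ on finite subsets of $J$, let
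\begin{align}
\widehat F(\nu,Y)&\eqdef\sum_{S\subset Y}F(S)\,\chi(S)\,\mathsf v(\nu_S,Y\setminus S),\nonumber\\
\mathsf S_m(\nu;F)&\eqdef\mathfrak g_m(A)\int_{J^m_<}\widehat F(\nu,Y)\,\mathsf W(\nu,Y)\,\Psi(\nu_Y)\,\dd Y.\label{Smdef}
\end{align}
These are the terms of our series. They have poles at resonances, which cancel in the sum. To cover all parameters at once we average each term over a circle.

\begin{defn}\label{DefSeries}
Let $\nu$ have real weights $a_l>-1$, with $A>-1$. A radius $0\le r<1+\min(A,\nu(\{0\}))$ is \emph{admissible} if, for some $c>0$, we have $\dist(A\pm r+k\theta,\mathbb Z)\ge c^{k+1}$ for all integers $k\ge0$. For such $r$, define
\begin{equation}\label{Sdef}
\mathsf S(\nu;F)\eqdef\sum_{m=0}^\infty\frac1{2\pi}\int_0^{2\pi}\mathsf S_m\big(\nu+r\ee^{\ii\omega}\D_0;F\big)\,\dd\omega .
\end{equation}
\end{defn}

By the Borel-Cantelli lemma, almost every $r$ in the allowed range is admissible, whatever $\beta$ and $\nu$ are. When $r=0$ is admissible there is no averaging. When $\beta$ is rational every small $r>0$ is admissible, and the average is the constant term of a Laurent expansion. Proposition \ref{PropLimit} shows that, for all the $F$ we use, \eqref{Sdef} does not depend on $r$ and its $m$-th term is at most $\exp(-\theta m^2\log m+\mathcal O(m^2))$ in modulus.

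Write $\mathbf 1$ for the constant function and $\mathbf 1_\emptyset$ for the indicator of the empty set. Our principal result is the following.

\begin{thm}\label{Thm1}
Let $\beta>0$ and $\Re\delta>-1/2$. Put $A=2\Re\delta$, $\eta=\Im\delta$ and $\nu=A\D_0$. For every compact interval $J\ni0$, every $n\ge0$ and almost every $X\in J_<^n$, the Janossy densities and the correlation functions of $\HP$ are
\begin{align}
\mathbf j_J(X)&=\mathfrak g_n(A)\,\chi(X)\,\mathsf W(\nu,X)\,\mathsf S(\nu_X;\mathbf 1_\emptyset),\label{Janossy}\\
\boldsymbol\rho^{(n)}(X)&=\mathfrak g_n(A)\,\chi(X)\,\mathsf W(\nu,X)\,\mathsf S(\nu_X;\mathbf 1).\label{Corr}
\end{align}
The case $\delta=0$ is $\Sine$.
\end{thm}

Let us spell this out for $\Sine$ when $\beta$ is irrational and not a Liouville number, which covers almost every $\beta$. For $n\ge1$ we can take $r=0$, and with $\Delta$ the Vandermonde determinant,
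\begin{equation}\label{SineFormula}
\mathbf j_J(X)=\sum_{m=0}^\infty\mathfrak g_{n+m}(0)\int_{J^m_<}\mathsf v(\beta\D_X,Y)\,|\Delta(X\cup Y)|^\beta\,\Psi(\beta\D_{X\cup Y})\,\dd Y.
\end{equation}
This has the shape of a Fredholm expansion. Indeed, for even $\beta$ the singularities are removable, $\mathsf v$ becomes $(-1)^m$, and $\mathfrak g_n(0)|\Delta(X)|^\beta\Psi(\beta\D_X)$ becomes Forrester's formula for $\boldsymbol\rho^{(n)}$. At $\beta=2$ we thus get the usual series of sine kernel determinants. For other $\beta$, the function $\Psi$ is the natural continuation of Forrester's formula: repeating a point $\beta$ times is read as multiplying its power sums by $\beta$. This continuation does not give the correlation function. The theorem says that it still determines the process, once the sign $(-1)^m$ is replaced by $\mathsf v$.

The second result evaluates the moments of the stochastic zeta function.

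\begin{thm}\label{Thm2}
Let $\beta,\delta,A,\eta,J$ be as in Theorem \ref{Thm1}. Let $\ell\ge0$, let $u_1,\dots,u_\ell\in J\setminus\{0\}$ be distinct, and let $a_1,\dots,a_\ell>-1$ satisfy $a_0\eqdef A-\sum_{l=1}^\ell a_l>-1$. Let $f:J\to\mathbb C$ be bounded with finitely many discontinuities, and $F(S)=\prod_{x\in S}f(x)$. Then
\begin{equation}\label{Moments}
\mathbb E\left[F(\HP\cap J)\prod_{l=1}^\ell\left|\boldsymbol\xi^{\beta,\delta}(u_l)\right|^{a_l}\right]=\mathsf S\Big(a_0\D_0+\sum_{l=1}^\ell a_l\D_{u_l};F\Big).
\end{equation}
\end{thm}

For $\ell=0$ this is the generating functional of the process. For a step function $f$ it is the scaling function of any number of merging root and jump singularities. Combining it with \eqref{FK} and Tonelli's theorem gives a deterministic expression for the Fyodorov-Keating constant.

\begin{cor}
Let $\beta,s>0$ and let $k\ge2$ be an integer with $2ks^2>\beta$. Then, with $\eta=0$ and $J$ the convex hull of $0,x_1,\dots,x_{k-1}$,
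\begin{equation*}
\mathfrak c^{(\beta)}(k;s)=\mathcal F^{(\beta)}_{k;s}\int_{\mathbb R^{k-1}}\mathsf S\big(2s(\D_0+\D_{x_1}+\dots+\D_{x_{k-1}});\mathbf 1\big)\,\dd x_1\cdots\dd x_{k-1}.
\end{equation*}
\end{cor}

Assiotis and Najnudel asked for the lower order terms of $\boldsymbol\rho^{(n)}$ when the points merge. Rescaling the integrals in \eqref{Corr} gives all of them, in an expansion that converges at every distance.

\begin{cor}\label{CorFusion}
Let $\beta$ be irrational and not Liouville, $n\ge1$, $X\in[0,1]^n_<$ and $s>0$. The continuous version of the $n$-th correlation function of $\Sine$ satisfies
\begin{equation*}
\boldsymbol\rho^{(n)}(sX)=\sum_{m=0}^\infty s^{\,m+\theta(n+m)(n+m-1)}H_m(s),
\end{equation*}
where $H_m$ is the entire function
\begin{equation*}
H_m(s)=\mathfrak g_{n+m}(0)\int_{[0,1]^m_<}\widehat{\mathbf 1}(\beta\D_X,Y)\,|\Delta(X\cup Y)|^\beta\,\Psi(\beta\D_{sX\cup sY})\,\dd Y.
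\end{equation*}
\end{cor}

The first terms can be compared with known results. For $X=\{0,1\}$, after division by $\mathfrak g_2(0)s^\beta$, the summands $m=0$ and $m=1$ begin with
\begin{equation*}
1-\frac{\beta^2s^2}{40(2\beta-1)}\qquad\text{and}\qquad\mathfrak g(2\beta)\frac{\Gamma(1+\beta)^2}{\Gamma(2+2\beta)}\Big(1-\frac1{\cos\pi\beta}\Big)s^{2\beta+1}.
\end{equation*}
These are the corrections found by Fang for $\beta>1/2$ and $\beta<1/2$ respectively \cite{Fang1,Fang2}. At $\beta=1/2$ the two poles cancel and leave Fang's term $\frac1{160}s^2\log s$. Similarly, \eqref{Moments} gives $\mathbb E|\boldsymbol\xi^{2,1}(2t)|=1-t^2/6+|t|^3/(9\pi)+\cdots$, which is Lenard's expansion for impenetrable bosons \cite{Lenard}.

Finally we turn to the hard edge. For $a>-1$, consider $N$ points of $(0,\infty)$ with density proportional to $|\Delta(X)|^\beta\prod_{x\in X}x^a\ee^{-x/N}$. Ram\'irez and Rider \cite{RamirezRider} proved, in a different normalisation, that they converge to a point process, which we call $\mathcal B_{\beta,a}$. Exact formulae for special parameters are surveyed in \cite{ForresterBook,FRS}.

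\begin{thm}\label{Thm3}
Let $\beta>0$, $a>-1$ and $J=[0,R]$. Formulae \eqref{Janossy} and \eqref{Corr} hold for $\mathcal B_{\beta,a}$, with $\nu=a\D_0$ and $\chi=1$, when the functions of Definition \ref{DefIngredients} are replaced by
\begin{gather*}
\mathfrak g^{\mathrm h}(A)=\frac{\theta^A\,\Gamma(1+\theta)}{\Gamma(1+A)\Gamma(1+A+\theta)},\qquad
\Psi^{\mathrm h}(\nu)=\sum_\lambda\frac{\theta^{|\lambda|}\,C_\lambda\big[p_n=-\frac1\theta\sum_la_lu_l^n\big]}{|\lambda|!\,\{A\}_\lambda},\\
\mathsf v^{\mathrm h}(\nu,\{y_1<\dots<y_m\})=\frac{(-1)^m}{[A+(m-1)\theta]_m}\prod_{p=1}^m\sin\pi\big(\nu([0,y_p))+(p-1)\theta\big).
\end{gather*}
\end{thm}

The soft edge is a limit of $\mathcal B_{\beta,a}$ as $a\to\infty$, but we do not obtain an explicit series there. Also, as with Fredholm expansions, large distance asymptotics cannot be read off term by term.

\subsection{On the proof}

As in \cite{AN}, a correlation function is an average of $\prod_{y}\prod_l|y-u_l|^{a_l}$ over the remaining particles $y$. Because of the absolute values, this average is not analytic where the $u_l$ collide. It would be analytic if each particle travelled on a contour passing above or below all the $u_l$. However, every particle would then acquire a phase, including those far away.

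The main idea is to sum over the two choices for each particle, with the weights of a trigonometric P\'olya urn. The addition formula for the sine then cancels the phases of all particles outside the convex hull of the $u_l$ (Lemma \ref{LemLocal}). What remains is a \emph{local} observable $\mathsf w$ whose average is analytic. Its Taylor coefficients can be computed when the weight at the origin is large, and then continued in that weight. This produces $\Psi$ (Theorem \ref{ThmTwisted}). The observables $\mathsf w$ form a triangular system, which we invert in closed form (Proposition \ref{PropInversion}). This produces $\mathsf v$, and with it every local observable.

Several ingredients have precedents. Relations with sine coefficients between Selberg-type integrals on different contours go back to Dotsenko and Fateev \cite{DF}; see \cite{FW} for their algebraic meaning. Forrester and Rains \cite{ForresterRains} used them to expand averages in the finite Jacobi ensemble with one moving point, and theirs is the closest earlier work in method. Expanding by the Cauchy identity and Kadell's integral is standard, see \cite{Kaneko,ItoyamaOota}. The constants $\mathfrak g(n\beta)$ appear in \cite{Fang2}. Our inversion formula resembles the multidimensional matrix inversions of $q$-series theory \cite{KS}; we prove it directly.

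\section{Proofs of main results}

Here we derive the theorems from two exact identities, Proposition \ref{PropInversion} and Theorem \ref{ThmTwisted}. These are established in Section \ref{SecIdentities}.

\begin{defn}
For a non-resonant charge $\nu$, and with $j,k$ as in \eqref{vdef}, let
\begin{equation*}
\mathsf w(\nu,Y)\eqdef\sum_{\sigma\in\{\pm1\}^Y}\frac{[\kappa_+]_j\,[\kappa_-]_k}{[A]_{j+k}}\,\phi(\nu,Y,\sigma).
\end{equation*}
\end{defn}

\begin{prop}\label{PropInversion}
Let $\nu$ be non-resonant and supported in $J\ni0$. For every $F$ and every finite $Y\subset\mathbb R$ avoiding the $u_l$,
\begin{equation*}
F(Y\cap J)\,\chi(Y)=\sum_{X\subset Y\cap J}\widehat F(\nu,X)\,\mathsf w(\nu_X,Y\setminus X).
\end{equation*}
\end{prop}

We will integrate this identity against the log-gas on a circle of length $2\pi N$. Let $\mathbb T_N=(-\pi N,\pi N)$ and $\mathsf s(y)=2N\sin(y/2N)$.

\begin{defn}
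For $0\le K\le N$ and a charge in $\mathbb T_N$ with $\Re a_l>-1$, let
\begin{align*}
\mathsf W_N(\nu,Y)&\eqdef\prod_{y<y'}\mathsf s(y'-y)^\beta\prod_{y\in Y}\ee^{\eta y/N}\prod_l|\mathsf s(y-u_l)|^{a_l},\\
\mathsf I_{N,K}(\nu;F)&\eqdef\int_{(\mathbb T_N)^K_<}F(Y\cap J)\,\chi(Y)\,\mathsf W_N(\nu,Y)\,\dd Y,\\
\mathsf T_{N,K}(\nu)&\eqdef\int_{(\mathbb T_N)^K_<}\mathsf w(\nu,Y)\,\mathsf W_N(\nu,Y)\,\dd Y,
\end{align*}
the last for non-resonant $\nu$. For $\Re A>-1$, let $\mathsf Z_{N,K}(A)\eqdef\mathsf I_{N,K}(A\D_0;\mathbf 1)$.
\end{defn}

For $0<|\varphi|<\pi$ we have
\begin{equation*}
(1-\ee^{-\ii\varphi})^{\kappa_+}(1-\ee^{\ii\varphi})^{\kappa_-}=|2\sin(\varphi/2)|^A\,\ee^{\eta(\varphi-\pi\sgn\varphi)}.
\end{equation*}
So for real $A$, the function $\chi(Y)\mathsf W_N(A\D_0,Y)/\mathsf Z_{N,K}(A)$ is the density of $\mathcal{CJ}_{K,\beta,\kappa_+}$ with the angles multiplied by $N$. For all $\Re A>-1$, the Morris integral \cite[Chapter 4]{ForresterBook} gives
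\begin{equation}\label{Morris}
\mathsf Z_{N,K}(A)=\frac{(2\pi)^KN^{K(1+A)+\theta K(K-1)}}{K!}\prod_{k=0}^{K-1}\frac{\Gamma(1+A+k\theta)\,\Gamma(1+(k+1)\theta)}{\Gamma(1+\kappa_++k\theta)\Gamma(1+\kappa_-+k\theta)\Gamma(1+\theta)},
\end{equation}
which is holomorphic in $A$ and does not vanish.

\begin{lem}\label{LemNorm}
For $0\le m\le K$ we have $\mathsf Z_{N,K-m}(A+m\beta)/\mathsf Z_{N,K}(A)=\mathfrak g_m(A)\Lambda_{N,K,m}(A)$, where
\begin{equation*}
\Lambda_{N,K,m}(A)=\prod_{k=0}^{m-1}\frac{K-k}N\,\frac{\Gamma(1+A+(K+k)\theta)}{(N\theta)^{A+k\beta}\,\Gamma(1+(K-k)\theta)}.
\end{equation*}
Let $K=N-n$ with $n$ fixed, and let $A$ range over a compact subset of $\{\Re A>-1\}$. Then $\Lambda_{N,K,m}(A)\to1$ for each $m$. For large $N$ and $1\le m\le K$,
\begin{equation*}
|\Lambda_{N,K,m}(A)|\le\ee^{Cm^2},\qquad|\mathfrak g_m(A)|\le\ee^{-\theta m^2\log m+Cm^2}.
\end{equation*}
\end{lem}

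\begin{proof}
For $m=1$ the identity follows by cancelling factors in \eqref{Morris}, and the general case follows by iteration. Each factor of $\Lambda$ with fixed $k$ tends to $1$, uniformly in $A$. This also bounds the finitely many factors for which $b=\Re A+k\beta$ can be negative. For the others, take $x=1+(K-k)\theta$ and use $|\Gamma(z)|\le\Gamma(\Re z)$ and $\Gamma(x+b)/\Gamma(x)\le(x+b)^b$. Since $x+b\le CN$, the $k$-th factor is at most $C^{k+1}$. Lastly, Stirling's formula gives $\log|\mathfrak g(A+k\beta)|=-\beta k\log k+\mathcal O(k+1)$, and we sum over $k<m$.
\end{proof}

Let $P_\lambda$ be the monic Jack functions and $Q_\lambda=b_\lambda P_\lambda$ their duals. They have real coefficients, $b_\lambda>0$, and they satisfy the Cauchy identity \cite[Section VI.10]{Macdonald}
\begin{equation}\label{Cauchy}
\sum_\lambda P_\lambda[p_n=c_n']\,Q_\lambda[p_n=c_n]=\exp\Big(\theta\sum_{n\ge1}\frac{c_n'c_n}n\Big).
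\end{equation}
In particular $P_\lambda[p_n=\mathbf 1_{n=1}]\,Q_\lambda=\theta^{|\lambda|}C_\lambda/|\lambda|!$. The finite $N$ version of $\Psi$ is
\begin{equation*}
\Psi_{N,K}(\nu)\eqdef\ee^{\frac{\ii K}{2N}\sum_la_lu_l}\sum_\lambda\frac{\{\kappa_+\}_\lambda}{\{A\}_\lambda}P_\lambda[p_n=K]\,Q_\lambda\Big[p_n=-\frac1\theta\sum_la_l\big(1-\ee^{-\ii u_l/N}\big)^n\Big].
\end{equation*}
By homogeneity, it converges term by term to $\Psi(\nu)$ when $N\to\infty$ and $K/N\to1$.

Call a compact set $\mathcal K\subset\mathbb C$ \emph{tame} if there is $c\in(0,1)$ with $\dist(\mathcal K+k\theta,\mathbb Z)\ge c^{k+1}$ for all integers $k\ge0$. A circle with real centre is closest to the integers at one of its real points. Hence the circle of centre $A$ and admissible radius $r$ is tame. Write $\|\nu\|=\sum_l|a_l|$.

\begin{lem}\label{LemSeries}
Let $\mathcal K$ be tame. There is $C=C(\beta,\mathcal K)\ge1$ with the following property. Suppose that $R\ge1$ and
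\begin{equation}\label{Hyp}
A\in\mathcal K+\beta\mathbb Z_{\ge0},\qquad \max_l|u_l|\le\frac R{1+|\eta|},\qquad N\ge CR,\qquad0\le K\le N,
\end{equation}
where the $u_l$ may be complex. Then, in both $\Psi_{N,K}(\nu)$ and $\Psi(\nu)$, the moduli of the terms with $|\lambda|=d$ add up to at most $2^{-d}\exp\big(C(R^2+\|\nu\|^2)\big)$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{RatioBound}
\left|\{\kappa_+\}_\lambda/\{A\}_\lambda\right|\le\big(C_1(1+|\eta|)\big)^{|\lambda|},\qquad C_1=C_1(\beta,\mathcal K).
\end{equation}
Write $A=A_0+m\beta$ with $A_0\in\mathcal K$. Consider the row $p$ of $\lambda$, of length $L\ge1$, and put $B=2m+p$. Its denominator is $\prod_{q=0}^{L-1}(x-q)$ with $x=A_0+(B-1)\theta$, and $\Re x\ge\theta B-C_0$ for a constant $C_0$. Each factor of its numerator is at most $C(1+|\eta|)(B+L)$ in modulus.

If $\theta B\ge2(C_0+L)$, then $|x-q|\ge\theta B/2$ for every $q<L$, so each of the $L$ ratios is at most $C(1+|\eta|)$. Otherwise $B\le C_2L$. Arrange the numbers $|x-q|$ in increasing order. The first is at least $c^B$, and the $(q+1)$-th is at least $q/2$. The denominator is therefore at least $c^{C_2L}2^{-L}(L-1)!$, while the numerator is at most $(C(1+|\eta|)L)^L$. In both cases the row contributes at most $(C_1(1+|\eta|))^L$, which proves \eqref{RatioBound}.

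By homogeneity, it remains to bound $C_1^d\sum_{|\lambda|=d}|P_\lambda[p_n=c_n']\,Q_\lambda[p_n=c_n]|$, where
\begin{equation*}
c_n'=KN^{-n},\qquad c_n=-\frac1\theta\sum_la_l\Big((1+|\eta|)N\big(1-\ee^{-\ii u_l/N}\big)\Big)^n.
\end{equation*}
Here $|c_n'|\le N^{1-n}$ and $|c_n|\le\|\nu\|(2R)^n/\theta$. Applying \eqref{Cauchy} to a sequence and its conjugate gives, for any $z>0$,
\begin{equation*}
\sum_{|\lambda|=d}b_\lambda\big|P_\lambda[p_n=c_n]\big|^2\le z^{-2d}\exp\Big(\theta\sum_{n\ge1}\frac{|c_n|^2z^{2n}}n\Big).
\end{equation*}
For $(c_n)$ take $z=1/(4R)$, so that the exponential is at most $\ee^{\|\nu\|^2/\theta}$. For $(c_n')$ take $z=8C_1R$. This is at most $N/2$ if $C$ is large, and the exponential is then at most $\ee^{2\theta z^2}$. The Cauchy-Schwarz inequality gives the claim for $\Psi_{N,K}$, since the prefactor is at most $\ee^{R\|\nu\|/2}$. Letting $K=N\to\infty$ gives it for $\Psi$.
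\end{proof}

We can now state the second identity. It is the reason for introducing $\mathsf w$.

\begin{thm}\label{ThmTwisted}
Let $\mathcal K$ be tame, and let $\nu$ be a charge satisfying \eqref{Hyp}, with $\Re a_l>-1$ and $\Re A>-1$. Then
\begin{equation*}
\mathsf T_{N,K}(\nu)=\mathsf Z_{N,K}(A)\,\Psi_{N,K}(\nu).
\end{equation*}
\end{thm}

\begin{prop}\label{PropLimit}
Let $\nu$ and $r$ be as in Definition \ref{DefSeries}. Let $F$ be measurable with $|F(S)|\le C^{1+|S|}$, and fix $n\ge0$. Then the $m$-th term of \eqref{Sdef} is at most $\exp(-\theta m^2\log m+\mathcal O(m^2))$ in modulus, and
\begin{equation}\label{Limit}
\frac{\mathsf I_{N,N-n}(\nu;F)}{\mathsf Z_{N,N-n}(A)}\longrightarrow\mathsf S(\nu;F)\qquad\text{as }N\to\infty.
\end{equation}
If the weights away from the origin are positive, then for large $N$ the ratio in \eqref{Limit} is bounded uniformly in $N$ and in their positions in $J$.
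\end{prop}

\begin{proof}
Let $K=N-n$ and $\nu^\varepsilon=\nu+\varepsilon\D_0$, and take $|\varepsilon|=r$. Multiply the identity of Proposition \ref{PropInversion} for $\nu^\varepsilon$ by
\begin{equation*}
\mathsf W_N(\nu^\varepsilon,Y)=\mathsf W_N(\nu^\varepsilon,X)\,\mathsf W_N(\nu^\varepsilon_X,Y\setminus X)
\end{equation*}
and integrate over $Y$. The integral over $Y\setminus X$ is $\mathsf T_{N,K-|X|}(\nu_X^\varepsilon)$. For large $N$, Theorem \ref{ThmTwisted} applies to all these charges at once, with $\mathcal K$ the circle of centre $A$ and radius $r$. With Lemma \ref{LemNorm} we obtain the exact formula
\begin{multline}\label{FiniteN}
\frac{\mathsf I_{N,K}(\nu^\varepsilon;F)}{\mathsf Z_{N,K}(A+\varepsilon)}=\sum_{m=0}^K\mathfrak g_m(A+\varepsilon)\,\Lambda_{N,K,m}(A+\varepsilon)\\
\times\int_{J^m_<}\widehat F(\nu^\varepsilon,X)\,\mathsf W_N(\nu^\varepsilon,X)\,\Psi_{N,K-m}(\nu^\varepsilon_X)\,\dd X.
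\end{multline}
The left side is holomorphic in $|\varepsilon|<1+\min(A,\nu(\{0\}))$. Its mean over $|\varepsilon|=r$ is therefore the ratio in \eqref{Limit}.

We bound the factors on the right, uniformly in $\varepsilon$ and in large $N$. The function $\widehat F(\nu^\varepsilon,X)$ is a sum of $3^m$ terms. In each, the numerator is at most $C^{m+1}$, and the denominator is a product of at most $m$ numbers $\sin\pi(A+\varepsilon+k\theta)$ with $0\le k\le2m$. Since $|\sin\pi z|\ge2\dist(z,\mathbb Z)$, tameness gives $|\widehat F|\le\ee^{C(1+m^2)}$. Lemma \ref{LemSeries} gives the same bound for $\Psi_{N,K-m}(\nu_X^\varepsilon)$, and shows that it tends to $\Psi(\nu^\varepsilon_X)$. Also $\mathsf W_N\to\mathsf W$, and
\begin{equation*}
|\mathsf W_N(\nu^\varepsilon,X)|\le\ee^{Cm^2}\prod_{x\in X}\Big(|x|^{-r}\prod_l|x-u_l|^{a_l}\Big).
\end{equation*}
The function in brackets is integrable on $J$. Its integral is bounded uniformly in the positions if only the origin can carry a negative weight. By Lemma \ref{LemNorm}, the $m$-th term of \eqref{FiniteN} is at most $\exp(-\theta m^2\log m+C(1+m^2))$. All the claims now follow by dominated convergence in $\varepsilon$, $m$ and $X$.
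\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
For the rescaled ensemble $\mathcal{CJ}_{N,\beta,\delta}$, the Janossy density and the correlation function at $X\in J^n_<$ are
\begin{equation*}
\frac{\mathsf Z_{N,N-n}(A+n\beta)}{\mathsf Z_{N,N}(A)}\,\chi(X)\,\mathsf W_N(\nu,X)\,\frac{\mathsf I_{N,N-n}(\nu_X;F)}{\mathsf Z_{N,N-n}(A+n\beta)},
\end{equation*}
with $F=\mathbf 1_\emptyset$ and $F=\mathbf 1$ respectively. By Lemma \ref{LemNorm} and Proposition \ref{PropLimit}, they converge pointwise to the right sides of \eqref{Janossy} and \eqref{Corr}. They are dominated by a constant times $\prod_{x\in X}|x|^A$, so they also converge in $L^1(J^n_<)$.

It remains to identify the limits. The bound for $n=1$, on a larger interval, shows that $\HP$ almost surely avoids any given point, in particular the endpoints of $J$. Hence the restrictions to $J$ converge in law, and \eqref{Janossy} follows. The bounds for all $n$ show that every moment of the number of points in $J$ is bounded in $N$. Sums of a bounded continuous function over $n$-tuples of points in $J$ are thus uniformly integrable, and \eqref{Corr} follows.
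\end{proof}

\begin{proof}[Proof of Corollary \ref{CorFusion}]
For such $\beta$, $\dist(k\theta,\mathbb Z)$ is bounded below by a constant times a negative power of $k$, so $r=0$ is admissible. By the bounds in the proof of Proposition \ref{PropLimit}, the right side of \eqref{Corr} is continuous on $J^n_<$. Take $J=[0,s]$ and rescale the integration variables. This leaves $\widehat{\mathbf 1}$ unchanged. Lemma \ref{LemSeries} shows that $H_m$ is entire.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
Let $Y$ be the rescaled ensemble $\mathcal{CJ}_{N,\beta,\delta}$. At a real point $u$, the left side of \eqref{LV} has modulus $\prod_{y\in Y}|\mathsf s(y-u)/\mathsf s(y)|$. The finite $N$ version of the expectation in \eqref{Moments} is therefore $\mathsf I_{N,N}(\nu;F)/\mathsf Z_{N,N}(A)$, where $\nu$ is the charge in \eqref{Moments}. It tends to $\mathsf S(\nu;F)$ by Proposition \ref{PropLimit}.

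The random variables under these expectations converge almost surely. This follows from \eqref{LV} and Hurwitz's theorem, because $\HP$ avoids the $u_l$, the endpoints of $J$ and the discontinuities of $f$. For $p>1$ close to $1$, the hypotheses still hold for $pa_1,\dots,pa_\ell$ and $|f|^p$. Proposition \ref{PropLimit} then shows that the variables are bounded in $L^p$, so their expectations converge to that of the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
It suffices to prove the hard edge version of \eqref{FiniteN}, with the same bounds. The proofs of Proposition \ref{PropLimit} and Theorem \ref{Thm1} then apply unchanged. To lighten the notation we absorb $\varepsilon$ into $\nu$ and $A$.

Apply \eqref{FiniteN} with $\eta=-h$, the interval $J/h$, the positions $u_l/h$ and the function $F(h\,\cdot)$. By \eqref{Hyp}, the threshold for $N$ can be chosen independently of $h\ge1$. Substitute $x=hy$ in all integrals, and let $h\to\infty$ with $N$ and $K$ fixed.

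On the left, parametrise the circle by $y\in(0,2\pi N)$. The factor $\chi(\{y\})\ee^{\eta y/N}$ becomes $\ee^{\pi h}\ee^{-x/N}$, and the part $y>\pi N$ is exponentially negligible. The left side thus tends to
\begin{equation*}
\frac{\int_{(0,\infty)^K_<}F(X\cap J)\,\mathsf W(\nu,X)\prod_{x\in X}\ee^{-x/N}\,\dd X}{\int_{(0,\infty)^K_<}\mathsf W(A\D_0,X)\prod_{x\in X}\ee^{-x/N}\,\dd X}.
\end{equation*}
The denominator is the Laguerre case of Selberg's integral, a non-zero multiple of $\prod_{k<K}\Gamma(1+A+k\theta)$.

On the right, $\Lambda$ does not depend on $h$. Stirling's formula gives $\mathfrak g(A)\sim h^{A+1}\ee^{-\pi h}\mathfrak g^{\mathrm h}(A)$. The powers of $h$ in $\mathfrak g_m$ cancel those coming from $\mathsf W_N\,\dd X$, and $\mathsf W_N$ turns into $\mathsf W\prod\ee^{-x/N}$. Since $\{\kappa_+\}_\lambda\sim(-\ii h)^{|\lambda|}$, and Lemma \ref{LemSeries} is uniform in $h$, the function $\Psi_{N,K}$ tends to
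\begin{equation*}
\sum_\lambda\frac1{\{A\}_\lambda}P_\lambda[p_n=KN^{-n}]\,Q_\lambda\Big[p_n=-\frac1\theta\sum_la_lu_l^n\Big].
\end{equation*}
This series inherits the bound of that lemma, and it tends to $\Psi^{\mathrm h}$ as $N\to\infty$ with $K/N\to1$.

Next, $\sin\pi(z\mp\ii h)\sim\pm\ee^{\pi h}\ee^{\pm\ii\pi z}/2\ii$. For $Y=\{y_1<\dots<y_m\}$ this gives
\begin{equation*}
\ee^{-\pi hm}[\kappa_++k\theta]_j[\kappa_-+j\theta]_k\longrightarrow\prod_{y\in Y}\frac{\sigma_y}{2\ii}\,\ee^{\frac{\ii\pi}2\sigma_y(A+(m-1)\theta)}.
\end{equation*}
In $\phi$, the coefficient of $\frac{\ii\pi}2\sigma_{y_p}$ is $2\nu([0,y_p))-A+(2p-1-m)\theta$. The sum over $\sigma$ therefore factorises in the limit, and $\ee^{-\pi hm}\mathsf v\to\mathsf v^{\mathrm h}$. Together with $\chi(S)=\ee^{\pi h|S|}$, this absorbs the exponentials in $\mathfrak g_m$. Finally, $\mathfrak g^{\mathrm h}$ and $\mathsf v^{\mathrm h}$ obey the upper bounds used for $\mathfrak g$ and $\mathsf v$, by Stirling's formula and tameness.
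\end{proof}

\section{Proof of the two identities}\label{SecIdentities}

The algebra in this section rests on the addition formula, in the form
\begin{equation}\label{Addition}
\sin\pi(x+x')=\ee^{\pm\ii\pi x'}\sin\pi x+\ee^{\mp\ii\pi x}\sin\pi x'.
\end{equation}
Its first consequence is that $\mathsf w$ is local.

\begin{lem}\label{LemLocal}
If $y\in Y$ lies to the left of the other points of $Y$ and of all the $u_l$, then $\mathsf w(\nu,Y)=\ee^{\pi\eta}\,\mathsf w(\nu,Y\setminus\{y\})$. If it lies to their right, the same holds with $\ee^{-\pi\eta}$.
\end{lem}

\begin{proof}
Fix the signs on $Y\setminus\{y\}$, with $j$ plus and $k$ minus signs. Put $x=\kappa_++j\theta$ and $x'=\kappa_-+k\theta$, and suppose that $y$ is on the left.

Adding $y$ with $\sigma_y=1$ multiplies the coefficient by $\sin\pi x/\sin\pi(x+x')$, and multiplies $\phi$ by $\ee^{-\ii\pi(A/2+k\theta)}=\ee^{\pi\eta}\ee^{-\ii\pi x'}$. With $\sigma_y=-1$ the two factors are $\sin\pi x'/\sin\pi(x+x')$ and $\ee^{\ii\pi(A/2+j\theta)}=\ee^{\pi\eta}\ee^{\ii\pi x}$. By \eqref{Addition}, the two contributions add up to $\ee^{\pi\eta}$. If $y$ is on the right, both factors from $\phi$ are inverted, and we use the other sign in \eqref{Addition}.
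\end{proof}

Next we show that $\mathsf v$ inverts $\mathsf w$.

\begin{lem}\label{LemInverse}
For non-resonant $\nu$ and $Y\neq\emptyset$,
\begin{equation*}
\sum_{Z\subset Y}\mathsf w(\nu,Z)\,\mathsf v(\nu_Z,Y\setminus Z)=0.
\end{equation*}
\end{lem}

\begin{proof}
The signs on $Z$ and on $Y\setminus Z$ combine into one $\sigma\in\{\pm1\}^Y$. We fix $\sigma$ and show that the sum over $Z$ vanishes. Let $\sigma$ have $n_+$ plus and $n_-$ minus signs, and let $n=n_++n_-$. Let $j$ and $k$ be the numbers of plus and minus signs in $Z$.

We begin with the phases. For $z\in Y$ put
\begin{equation*}
d_z=\sigma_z\sum_{y\in Y:\,\sigma_y=\sigma_z}\sgn(y-z).
\end{equation*}
As $z$ runs over the points of sign $\pm$, the number $d_z$ runs over the symmetric set $\mathcal D_\pm=\{1-n_\pm,3-n_\pm,\dots,n_\pm-1\}$. From the definition of $\phi$,
\begin{equation*}
\frac{\phi(\nu,Z,\sigma)\,\phi(\nu_Z,Y\setminus Z,\sigma)}{\phi(\nu,Y,\sigma)}=\prod_{z\in Z}\prod_{y\in Y\setminus Z}\ee^{\frac{\ii\pi\theta}2(\sigma_y+\sigma_z)\sgn(y-z)}=\prod_{z\in Z}\ee^{\ii\pi\theta d_z}.
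\end{equation*}
In the last step we let $y$ run over all of $Y$, which is allowed by antisymmetry.

The product of the coefficients in $\mathsf w(\nu,Z)$ and $\mathsf v(\nu_Z,Y\setminus Z)$ is $(-1)^{n-j-k}$ times
\begin{multline*}
\frac{[\kappa_+]_j[\kappa_-]_k}{[A]_{j+k}}\cdot\frac{[\kappa_++(j+n_-)\theta]_{n_+-j}\,[\kappa_-+(k+n_+)\theta]_{n_--k}}{[A+(j+k+n-1)\theta]_{n-j-k}}\\
=\frac{[\kappa_+]_n[\kappa_-]_n}{[A]_{2n-1}}\,\mathcal R(\kappa_++j\theta,\kappa_-+k\theta),\qquad\text{where }\ \mathcal R(x,x')=\frac{[x+x']_{n-1}}{[x]_{n_-}[x']_{n_+}}.
\end{multline*}
This holds for generic $\kappa_\pm$, which is enough by continuity. So we must prove the identity of meromorphic functions
\begin{equation}\label{Goal}
\sum_{Z\subset Y}\mathcal R(x+j\theta,x'+k\theta)\prod_{z\in Z}\big(-\ee^{\ii\pi\theta d_z}\big)=0.
\end{equation}

The numerator $[x+x']_{n-1}$ is a linear combination, with constant coefficients, of the functions
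\begin{equation*}
\ee^{\ii\pi(px'-p'x)}[x]_p[x']_{p'},\qquad p,p'\ge0,\quad p+p'=n-1.
\end{equation*}
This follows by induction on $n$, applying \eqref{Addition} to $x+p\theta$ and $x'+p'\theta$. For each such function, either $p\ge n_-$ or $p'\ge n_+$.

Suppose that $p\ge n_-$. The corresponding part of $\mathcal R$ is a function of $x'$ times $\ee^{-\ii\pi p'x}[x+n_-\theta]_{p-n_-}$. Since $p'+p-n_-=n_+-1$, the latter is a linear combination of the $\ee^{\ii\pi dx}$ with $d\in\mathcal D_+$. For each of these, the sum in \eqref{Goal} over the points of $Z$ with a plus sign produces the factor
\begin{equation*}
\prod_{z\in Y:\,\sigma_z=1}\big(1-\ee^{\ii\pi\theta(d+d_z)}\big).
\end{equation*}
It vanishes, because $d_z=-d$ for some $z$. The case $p'\ge n_+$ is the same with $x'$ and $\mathcal D_-$. This proves \eqref{Goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropInversion}]
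Use Lemma \ref{LemLocal} to remove the points of $Y$ outside $J$, outermost first. Since $0\in J$, both sides lose the same factor $\chi(Y\setminus J)$. We may thus assume that $Y\subset J$.

Define square matrices indexed by the subsets of $Y$, by $\mathbf w(S,X)=\mathsf w(\nu_S,X\setminus S)$ and $\mathbf v(S,X)=\mathsf v(\nu_S,X\setminus S)$ if $S\subset X$, and by zero otherwise. Their diagonal entries equal $1$. Lemma \ref{LemInverse}, applied to the charges $\nu_S$, says that $\mathbf{wv}$ is the identity. Hence $\mathbf{vw}$ is the identity too. The right side of the proposition is
\begin{equation*}
\sum_{S\subset Y}F(S)\,\chi(S)\,(\mathbf{vw})(S,Y)=F(Y)\,\chi(Y).\qedhere
\end{equation*}
\end{proof}

We turn to the average of $\mathsf w$. The phases $\phi$ were chosen to make the next lemma true.

\begin{lem}\label{LemHolo}
Fix $N$, $K$ and the number of atoms of $\nu$. Then $[A]_K\mathsf T_{N,K}(\nu)$ extends to a holomorphic function of the weights $a_l\in\mathbb C$ and of the positions in the polydisc $|u_l|<\pi N$.
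\end{lem}

\begin{proof}
Write $\mathsf s(z)=z\,\mathsf h(z)$. The even function $\mathsf h$ has a holomorphic logarithm on $|z|<2\pi N$ that vanishes at $0$. We use it to define the powers of $\mathsf h$. The power $\mathsf h^\beta$ is continuous on the closed disc.

Split $Y$ according to the signs. Then $[A]_K\mathsf T_{N,K}=\sum_{j+k=K}[\kappa_+]_j[\kappa_-]_k\,\mathcal I_{j,k}$, where $\mathcal I_{j,k}$ is the integral over $z_1<\dots<z_j$ and $z_1'<\dots<z_k'$ in $\mathbb T_N$ of
\begin{multline*}
H\prod_{p<q}(z_q-z_p)^\beta\prod_{p<q}(z'_q-z'_p)^\beta\prod_{p,q}\big(\ii(z_p-z_q')\big)^\beta\\
\times\prod_{p,l}\big(\ii(z_p-u_l)\big)^{a_l}\prod_{q,l}\big(-\ii(z'_q-u_l)\big)^{a_l}.
\end{multline*}
Here $H$ collects the powers of $\mathsf h$ and the factors $\ee^{\eta y/N}$. The displayed powers are principal, and they produce exactly the factor $\phi$.

For $0<\tau\le1$, move the variables onto two half-ellipses,
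\begin{equation*}
z_p=-\pi N(\cos\omega_p+\ii\tau\sin\omega_p),\qquad z'_q=-\pi N(\cos\omega'_q-\ii\tau\sin\omega'_q),
\end{equation*}
where both sequences of angles increase in $(0,\pi)$. The bases of all the displayed powers now have positive real part. So the integrand defines a holomorphic form of top degree. It is closed, and it is continuous up to the boundary of the domain of angles.

As $\tau$ varies, each boundary face stays inside a complex hyperplane: either two variables coincide, or one of them equals $\pm\pi N$. The form vanishes on such a hyperplane. By Stokes' theorem, the integral does not depend on $\tau$. As $\tau\to0$ it tends to $\mathcal I_{j,k}$ by dominated convergence, since $|z-u_l|\ge|\Re z-u_l|$ and $\Re a_l>-1$.

At $\tau=1$ all variables have modulus $\pi N$, and
\begin{equation*}
(\pm\ii(z-u_l))^{a_l}=(\pm\ii z)^{a_l}(1-u_l/z)^{a_l}.
\end{equation*}
This expression, like $H$, is holomorphic in $a_l\in\mathbb C$ and $|u_l|<\pi N$, with locally uniform bounds. The lemma follows.
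\end{proof}

To compute Taylor coefficients we need a circular form of Kadell's integral. Close variants appear in \cite{ForresterJoint,AGS}; we include a proof.

\begin{lem}\label{LemKadell}
Let $A>|\lambda|+1$ be real. Let $(\varphi_j)$ have law $\mathcal{CJ}_{K,\beta,\kappa_+}$, and put $t_j=(1-\ee^{-\ii\varphi_j})^{-1}$. Then
\begin{equation*}
\mathbb E\left[P_\lambda(t_1,\dots,t_K)\right]=P_\lambda[p_n=K]\,\frac{\{\kappa_+\}_\lambda}{\{A\}_\lambda}.
\end{equation*}
\end{lem}

\begin{proof}
Both sides vanish if $\lambda$ has more than $K$ parts. Let $\Omega(t)=|\Delta(t)|^\beta\prod_jt_j^{\alpha-1}(1-t_j)^{\alpha'-1}$. For $\alpha,\alpha'>0$, Kadell's integral \cite{Kadell,Kaneko} states that the mean of $P_\lambda$ for the density proportional to $\Omega$ on $[0,1]^K$ is
\begin{equation}\label{Kadell}
P_\lambda[p_n=K]\,\frac{\{-\alpha-\theta(K-1)\}_\lambda}{\{-\alpha-\alpha'-2\theta(K-1)\}_\lambda}.
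\end{equation}
Our variables $t_j$ lie on $\frac12+\ii\mathbb R$. We have $1-t_j=\overline{t_j}$, $|\dd\varphi_j|=|\dd t_j|/|t_j|^2$ and $|\ee^{\ii\varphi_j}-\ee^{\ii\varphi_k}|=|t_j-t_k|/|t_jt_k|$. So their density is again proportional to $\Omega$, now with
\begin{equation*}
\alpha=-\kappa_+-\theta(K-1),\qquad\alpha'=-\kappa_--\theta(K-1).
\end{equation*}
We must show that \eqref{Kadell} remains valid in this setting.

The operator $\mathcal Lf=\Omega^{-1}\sum_j\partial_j\big(t_j(1-t_j)\,\Omega\,\partial_jf\big)$ equals
\begin{equation*}
\sum_j\Big(t_j(1-t_j)\partial_j^2+\big(\alpha-(\alpha+\alpha')t_j\big)\partial_j\Big)+\beta\sum_{j\ne k}\frac{t_j(1-t_j)}{t_j-t_k}\partial_j ,
\end{equation*}
and it preserves symmetric polynomials. Let $f$ be such a polynomial, of degree at most $|\lambda|$. Integration by parts shows that $\mathcal Lf$ has mean zero in both settings. On the vertical line this uses $A>|\lambda|+1$, as $\Omega$ decays like $|t_j|^{-A-2}$. On $[0,1]^K$, the vanishing of the mean is a rational identity in $\alpha,\alpha'$ between the expressions \eqref{Kadell}. It therefore holds at our parameters too.

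It remains to see that these relations determine the means. The Jack polynomials are eigenfunctions of the degree-preserving part of $\mathcal L$. At our parameters, $\mathcal LP_\mu$ equals $P_\mu\sum_p\mu_p(A+\beta(p-1)-\mu_p+1)$ plus terms of lower degree. The eigenvalue is positive for $0<|\mu|\le|\lambda|$, and induction on the degree finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmTwisted}]
Write $\nu=a_0\D_0+\sum_{l=1}^\ell a_l\D_{u_l}$, where $a_0$ may be zero. By Lemmas \ref{LemHolo} and \ref{LemSeries}, both sides are holomorphic in $u=(u_1,\dots,u_\ell)$ inside the polydisc in \eqref{Hyp}, and continuous on its closure. It is enough to compare their Taylor coefficients at $u=0$ up to an arbitrary degree $d$.

These coefficients are meromorphic in $(a_0,\dots,a_\ell)\in\mathbb C^{\ell+1}$. For the left side this is Lemma \ref{LemHolo}. For the right side it follows from \eqref{Morris}, since only partitions with $|\lambda|\le d$ contribute. We may therefore assume that the weights are positive, with $A>d+2$ and $\nu$ non-resonant. The case $K=0$ is trivial.

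Let $u_1,\dots,u_\ell$ be real, distinct and non-zero, and let $\epsilon=\max_l|u_l|$ tend to zero with everything else fixed. Put $t_y=(1-\ee^{-\ii y/N})^{-1}$ and $\zeta_l=1-\ee^{-\ii u_l/N}$. Then
\begin{equation*}
\frac{\mathsf s(y-u_l)}{\mathsf s(y)}=\ee^{\ii u_l/2N}(1-\zeta_lt_y),\qquad|\zeta_lt_y|=\left|\frac{\mathsf s(u_l)}{\mathsf s(y)}\right|.
\end{equation*}
Let $E$ be the set of configurations with no point in $[-2\epsilon,2\epsilon]$. Since $\mathsf w$ is bounded, the complement of $E$ contributes $\mathcal O(\epsilon^{A+1})$ to $\mathsf T_{N,K}(\nu)$. On $E$, Lemma \ref{LemLocal} gives $\mathsf w=\chi$, and $|\zeta_lt_y|\le3/4$ for small $\epsilon$. Hence, on $E$,
\begin{equation*}
\mathsf w(\nu,Y)\,\mathsf W_N(\nu,Y)=\chi(Y)\,\mathsf W_N(A\D_0,Y)\,\ee^{\frac{\ii K}{2N}\sum_la_lu_l}\prod_{y\in Y}\prod_{l=1}^\ell(1-\zeta_lt_y)^{a_l}.
\end{equation*}
By \eqref{Cauchy} and Taylor's theorem, the last product equals
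\begin{equation*}
\sum_{|\lambda|\le d}P_\lambda(t)\,Q_\lambda\Big[p_n=-\frac1\theta\sum_{l=1}^\ell a_l\zeta_l^n\Big]+\mathcal O\Big(\big(\epsilon\max_y|t_y|\big)^{d+1}\Big).
\end{equation*}
Outside $E$, the quantity $\epsilon\max_y|t_y|$ is bounded below. The finite sum is therefore itself bounded there by the error term, and we may integrate it over all configurations. Since $A>d+2$, the function $\max_y|t_y|^{d+1}$ is integrable against $\mathsf W_N(A\D_0,Y)$. We conclude that
\begin{equation*}
\frac{\mathsf T_{N,K}(\nu)}{\mathsf Z_{N,K}(A)}=\ee^{\frac{\ii K}{2N}\sum_la_lu_l}\sum_{|\lambda|\le d}\mathbb E\left[P_\lambda(t)\right]Q_\lambda\Big[p_n=-\frac1\theta\sum_{l=1}^\ell a_l\zeta_l^n\Big]+\mathcal O(\epsilon^{d+1}).
\end{equation*}
By Lemma \ref{LemKadell}, the main term is the part of $\Psi_{N,K}(\nu)$ with $|\lambda|\le d$. The estimate holds on a dense set of real $u$ near $0$, so the Taylor coefficients agree up to degree $d$.
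\end{proof}

\end{document}
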